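\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\dS}{\mathsf{dS}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sL}{\mathsf{L}}
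\newcommand{\sD}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Exp}{Exp}

\begin{document}

\title[Cosmic no-hair from Ricci bounds]{A cosmic no-hair theorem from timelike Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a cosmic no-hair theorem without symmetry, smallness, bounds on the curvature tensor, or a matter model. Consider a spatially closed, globally hyperbolic spacetime with positive cosmological constant whose matter obeys the strong energy condition. Assume one Cauchy hypersurface expands faster than the flat slices of de Sitter spacetime, and Cauchy hypersurfaces whose expansion approaches the de Sitter rate from above reach arbitrarily late times. Then the volume below them grows at the de Sitter rate, and asymptotically all of it is locally de Sitter: at a typical event, causal diamonds of any given height converge to their de Sitter counterparts as metric measure spacetimes.

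The late hypersurfaces exist if the spacetime is future complete, obeys the weak energy condition, and has a spatial topology which admits no positive scalar curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Outline}
A lower bound on the Ricci tensor in timelike directions is the geometric form of an energy condition. The synthetic theory of such bounds \cite{BM,CM,McC} describes a spacetime only by its time separation function $l$ and its volume measure. Among its main results are singularity theorems, which explain why a universe must end. We ask what an energy condition says about a universe which does not end.

Consider a spacetime of dimension $n+1\geq 3$ with a positive cosmological constant, normalized to $\Lambda=n(n-1)/2$. The strong energy condition for its matter then reads
\begin{equation}\label{Eq:SEC}
\Ric(v,v)\geq -n\quad\text{for every unit timelike vector }v.
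\end{equation}
De Sitter spacetime saturates this bound, and its flat slices have mean curvature $H=n$. A compact Cauchy hypersurface with $H>n$ has a singularity in its past \cite{AG}. The \emph{cosmic no-hair conjecture} of Gibbons--Hawking \cite{GH} and Hawking--Moss \cite{HM} concerns its future: an expanding universe should become locally indistinguishable from de Sitter spacetime. Three kinds of results support it.
\begin{itemize}
\item \textbf{Symmetric universes.} Wald \cite{Wald} proved the conjecture for homogeneous cosmologies not of Bianchi type IX, using only energy conditions. His starting point is that the Hamiltonian constraint forces $H\geq n$. Two-dimensional symmetry orbits are treated by Andr\'easson--Ringstr\"om \cite{AR} and Creminelli--Hershkovits--Senatore--Vasy \cite{CHSV}.
\item \textbf{Perturbations.} Friedrich \cite{Fri}, Ringstr\"om \cite{Rin}, and many others proved the stability of accelerated expansion for specific matter models.
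\item \textbf{Large data.} Kleban--Senatore \cite{KS} showed that topology can force part of space to keep expanding. Moncrief--Mondal \cite{MM} studied a monotone reduced volume in constant mean curvature gauge. In dimension $2+1$, Creminelli--Senatore--Vasy \cite{CSV} obtained de Sitter asymptotics along mean curvature flow.
\end{itemize}
To our knowledge, local convergence to de Sitter spacetime has not been shown for large data without symmetry in dimension $3+1$ or higher. We prove it here. Since \eqref{Eq:SEC} does not control the curvature tensor, we measure convergence by the two objects on which the synthetic theory rests.

\subsection*{Results}
Let $\sD_r$ be the causal diamond between two events of de Sitter spacetime with time separation $r$. Roughly speaking, a causal diamond is \emph{$\eps$-close} to $\sD_r$ if, after removing volume $\eps$ from both, they admit a bijection which distorts time separations and volumes by at most $\eps$; see Definition~\ref{Def:Close}. A \emph{slice} is a smooth, compact, spacelike Cauchy hypersurface.

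\subsubsection*{Cosmic no-hair}
Our main result assumes an inhomogeneous version of Wald's inequality. It does not require geodesic completeness.

\begin{theorem}[Cosmic no-hair, cf.~Theorem~\ref{Th:Main}]\label{Th:Intro1}
Let a globally hyperbolic spacetime obey \eqref{Eq:SEC} and contain a slice $S$ with $H>n$. Let $\Sigma_j\subset I^+(S)$ be slices with $H\geq n$ and $\max H\to n$ whose time separation $d_j$ from $S$ tends to infinity. Then the region $W_j$ between $S$ and $\Sigma_j$ has volume comparable to $\e^{nd_j}$. Moreover, for every $r,\eps>0$, all events of $W_j$ outside a set of volume $\mathrm{o}(\vol[W_j])$ are future tips of causal diamonds which are $\eps$-close to $\sD_r$.
\end{theorem}

At these events, the shear and the matter contribution to the Raychaudhuri equation are exponentially small in $d_j$.

\subsubsection*{Applications}
In complete universes, the slices $\Sigma_j$ are supplied by topology.

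\begin{theorem}[Complete universes, cf.~Theorem~\ref{Th:Complete}]\label{Th:Intro2}
Let a globally hyperbolic, future timelike geodesically complete spacetime obey the strong and the weak energy condition with cosmological constant $\Lambda$. Assume it contains a slice $S$ with $H>n$ which admits no metric of positive scalar curvature. Then slices $\Sigma_j$ as in Theorem~\ref{Th:Intro1} exist, so its conclusions hold.
\end{theorem}

For $n=3$, this covers the torus and every closed orientable manifold with an aspherical prime factor \cite{GrL}. The topological assumption cannot be dropped (Example~\ref{Ex:Nariai}).

These results do not settle the strongest form of the conjecture. They concern almost all of the volume of $W_j$ rather than every observer, and the convergence is not smooth. The sets $W_j$ contain a definite fraction of all events within time $d_j$ from $S$, but we do not claim they exhaust the future of $S$.

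\subsection*{Motivation of the proof}
In flat coordinates, the de Sitter metric is $\eta^{-2}(\rd\eta^2-|\rd\xi|^2)$, where $\eta\to0$ in the far future. Translations in $\eta$ preserve the quantity
\begin{equation}\label{Eq:Interval}
2\,\eta(x)\,\eta(x')\,[\cosh l(x,x')-1].
\end{equation}
They map a late region of unit size to a tiny region at a fixed earlier time, and tiny regions of \emph{any} smooth spacetime are almost Minkowskian. It therefore suffices to find a flow which almost preserves \eqref{Eq:Interval} for most pairs of events, over arbitrarily long times.

This needs a time function whose full Hessian is close to the de Sitter one, with an error that is integrable in time. For distance functions we have no such bound near the cut locus. For constant mean curvature foliations we have none on the time derivative of the lapse. Instead, we use the function whose graph has constant mean curvature in one dimension higher. Its defect decays exponentially by a Bochner formula, and a segment inequality turns this into the desired invariance.

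Several ideas are borrowed. Adding a dimension is the device of Ilmanen's elliptic regularization \cite{Ilm}. Elliptic equations on spacetimes underlie the splitting proof of Braun--Gigli--McCann--Ohanyan--S\"amann \cite{BGMOS}; see also \cite{Oha}. Segment inequalities are due to Cheeger--Colding \cite{CC} and have Lorentzian versions in \cite{BM,GKOS}. Ours uses Liouville's theorem as in Colding \cite{Col}. Following pairs of points along a flow comes from Crippa--De Lellis \cite{CDL} and Colding--Naber \cite{CN}. A Lorentzian almost rigidity theorem under \emph{sectional} curvature bounds was recently proven in \cite{GGM}. The proof of Theorem~\ref{Th:Intro2} combines the scalar curvature obstruction of \cite{KS} with barrier arguments similar to those of Galloway--Ling \cite{GL}.

\subsection*{Organization}
Section~\ref{Sec:Framework} fixes the setting and collects the known results we use. Section~\ref{Sec:Time} constructs the time function, and Section~\ref{Sec:Decay} shows its defect decays. Section~\ref{Sec:Invariance} establishes the almost invariance of \eqref{Eq:Interval}. Theorems~\ref{Th:Intro1} and~\ref{Th:Intro2} are proven in Sections~\ref{Sec:Convergence} and~\ref{Sec:Applications}.

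\section{Framework}\label{Sec:Framework}

\subsection{Basic notions}
Let $(M,g)$ be a smooth, connected, globally hyperbolic spacetime of dimension $n+1\geq3$ and signature $+,-,\dots,-$. As in \cite{BM}, $l$ is the time separation function, equal to $-\infty$ on pairs which are not causally ordered, and $l_+$ is its positive part. For sets, $l(A,B)$ is the supremum of $l$ on $A\times B$, and $J(A,B):=J^+(A)\cap J^-(B)$.

A spacelike hypersurface has future unit normal $\nu$, induced Riemannian metric $h$, area measure $\rd A$, second fundamental form $K=\nabla\nu$ with traceless part $\mathring K$, and mean curvature $H=\tr K$.

We use the following standard facts \cite{BEE,McC,TG}. The function $l_+$ is continuous, and locally Lipschitz on $\{l>0\}$. The time separation from or to a slice is attained by normal geodesics. On the relevant side of the slice, it is locally Lipschitz, smooth near the slice, and has unit timelike gradient a.e.

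\begin{hypothesis}[Standing assumption]\label{Hyp}
Until Section~\ref{Sec:Applications}, we assume the following.
\begin{enumerate}[label=\textnormal{\alph*.}]
\item \textnormal{\textbf{Energy condition.}} The bound \eqref{Eq:SEC} holds.
\item \textnormal{\textbf{Initial expansion.}} $S$ is a slice with $H>n$.
\item \textnormal{\textbf{Persistent expansion.}} $\Sigma_j\subset I^+(S)$ are slices with $H\geq n$ such that $\max_{\Sigma_j}H\to n$ and $d_j:=l(S,\Sigma_j)\to\infty$.
\end{enumerate}
\end{hypothesis}

We set $W_j:=J(S,\Sigma_j)$, which is compact. The index $j$ is always taken large and is mostly suppressed. \emph{Constants $C$ never depend on $j$.}

\subsection{De Sitter diamonds}
Let $\dS:=(0,\infty)\times\R^n$ carry the metric $a^{-2}(\rd a^2-|\rd\xi|^2)$, with $a$ decreasing to the future. Dilations are isometries. For $p=(a,\xi)$ and $p'=(a',\xi')$,
\begin{equation}\label{Eq:q0}
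q_0(p,p'):=2\,a\,a'\,[\cosh l_+(p,p')-1]
\end{equation}
equals $(a-a')^2-|\xi-\xi'|^2$ if $p\leq p'$ and vanishes otherwise. In other words, $q_0$ is the square of the Minkowskian $l_+$. Set $\sD_r:=J((\e^r,0),(1,0))$.

\begin{definition}[Closeness]\label{Def:Close}
A causal diamond $J(x,z)\subset M$ is \emph{$\eps$-close} to $\sD_r$ if there are Borel sets $\mathsf A\subset\sD_r$ and $\mathsf B\subset J(x,z)$ and a Borel bijection $F\colon\mathsf A\to\mathsf B$ with the following properties.
\begin{enumerate}[label=\textnormal{\alph*.}]
\item \textnormal{\textbf{Small remainders.}} Both $\sD_r\setminus\mathsf A$ and $J(x,z)\setminus\mathsf B$ have volume at most $\eps$.
\item \textnormal{\textbf{Almost isometry.}} $F$ maps the tips of $\sD_r$ to $x$ and $z$, and $|l_+(Fp,Fp')-l_+(p,p')|\leq\eps$ for every $p,p'\in\mathsf A$.
\item \textnormal{\textbf{Almost preserved volume.}} Every Borel set $P\subset\mathsf A$ satisfies $\e^{-\eps}\,\vol[P]\leq\vol[F(P)]\leq\e^{\eps}\,\vol[P]$.
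\end{enumerate}
\end{definition}

\subsection{Comparison geometry}
The bound \eqref{Eq:SEC} implies the following Jacobian estimates along maximizing unit speed geodesics \cite{TG}.
\begin{itemize}
\item In polar coordinates about a point, the volume density at distance $s$ is at most $\sinh^ns$. Almost every chronologically related pair is joined by a unique maximizer.
\item The normal exponential map of a slice has Jacobian at most $\e^{Cs}$ at future distance $s$. In particular, $J^+(S)\cap\{l(S,\cdot)\leq t\}$ has finite volume.
\item If the slice has $H\geq n$, its Jacobian at past distance $s$ is at most $\e^{-ns}$.
\end{itemize}

\begin{lemma}[Focusing]\label{Le:Focus}
Let a timelike geodesic of length $r$ be longest among nearby curves joining two spacelike hypersurfaces. Then it is normal to both, and their mean curvatures $H_-$ at its past and $H_+$ at its future endpoint obey
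\[
H_+-n\leq\e^{-2r}\,(H_--n).
\]
\end{lemma}

\begin{proof}
Normality follows from the first variation. Sum the second variation of length over the fields $\e^se_i(s)$, where $e_1,\dots,e_n$ is a parallel orthonormal normal frame. This gives
\[
0\geq H_+\e^{2r}-H_--\int_0^r\e^{2s}\,[n-\Ric(\dot c,\dot c)]\,\rd s\geq H_+\e^{2r}-H_--n\,(\e^{2r}-1).\qedhere
\]
\end{proof}

\begin{lemma}[Area growth]\label{Le:Area}
We have $\area[\Sigma]\geq\e^{nd}/C$.
\end{lemma}

\begin{proof}
Fix $r_0>0$ such that all normal geodesics of $S$ exist up to time $r_0$. Let $c$ be a unit speed maximizer from $S$ to $\Sigma$. By compactness of $S$, the set $I^+(S)\cap I^-(c(r_0))$ has volume at least $1/C$. Each of its points lies on a maximizing past normal geodesic of $\Sigma$ at distance at least $d-r_0$. Hence $1/C\leq\area[\Sigma]\int_{d-r_0}^\infty\e^{-ns}\,\rd s$.
\end{proof}

\subsection{Prescribed mean curvature}
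We rely on the following existence theory of Bartnik \cite[\S\S3--4]{Bar84}, \cite{Bar88} and Gerhardt \cite{Ger83,Ger00}. It requires no curvature assumption.

\begin{theorem}[Bartnik, Gerhardt]\label{Th:BG}
Let $f$ be a smooth function on a smooth, globally hyperbolic spacetime.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item \textnormal{\textbf{Barriers.}} Let $S_-$ and $S_+\subset I^+(S_-)$ be slices with $H>f$ on $S_-$ and $H<f$ on $S_+$. Then some slice strictly between them has mean curvature $f$. If $f$ ranges over a $\mathrm C^\infty$-bounded set, these slices are uniformly spacelike and $\mathrm C^\infty$-precompact.
\item \textnormal{\textbf{Dirichlet problem.}} Let $\hat S$ be a smooth, compact, acausal, spacelike hypersurface with boundary whose domain of dependence is precompact. Then there is a spacelike hypersurface with mean curvature $f$, smooth up to its boundary, with the same boundary and domain of dependence as $\hat S$.
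\end{enumerate}
\end{theorem}

\begin{remark}[Normalization of $S$]\label{Re:Normal}
Choose $H_0$ with $n<H_0<\min\{\min_SH,\,2n/\sqrt3\}$. By Theorem~\ref{Th:BG}, there is a slice $S_0\subset I^+(S)$ with $H=H_0$. Once $\max_\Sigma H<H_0$, we have $\Sigma\subset I^+(S_0)$. Indeed, Lemma~\ref{Le:Focus} excludes $l(\Sigma,S_0)>0$, and $S_0$ cannot touch $\Sigma$ from the past. Replacing $S$ by $S_0$ changes $d$ and $\vol[W]$ by bounded amounts. \emph{We thus assume $S$ has constant mean curvature $H_0$.}
\end{remark}

\section{A steep time function}\label{Sec:Time}

\subsection{The equation}
We first fix some parameters. Let
\[
\bar H(s):=n+(H_0-n)\,\e^{-2s},\qquad\bar\gamma'=n-\bar H\,\bar\gamma,\qquad\bar\gamma(0)=1.
\]
If $Y$ solves $Y'=\bar HY$ with $Y(0)=1$, then $\bar\gamma=(1+n\int_0^sY)/Y$, while $Y=1+\int_0^s\bar HY$. Thus $n/H_0<\bar\gamma\leq1$. By the ODE, $1-\bar\gamma$ decays exponentially. We can therefore fix $\beta\in(0,1/2]$ with
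\[
n/H_0<\sqrt{1-\beta^2}<\inf\bar\gamma.
\]
Set $H_1:=n/\sqrt{1-\beta^2}$, so that $\max_\Sigma H<H_1<H_0$. For $0<N<1/\beta$, define the increasing function
\[
\gamma(N):=\sqrt{\frac{1-\beta^2}{1-\beta^2N^2}}.
\]
Note that $\gamma(1)=1$. On $(0,1]$, the quotient $\gamma'(N)/N$ lies between positive constants. The same is true for $(\gamma-N)/(1-N)$ on $(0,1)$, since
\[
\gamma^2-N^2=(1-N^2)\,\frac{1-\beta^2(1+N^2)}{1-\beta^2N^2}.
\]
Let $F_0$ solve $\gamma(F_0')=\bar\gamma(F_0)$ with $F_0(0)=0$. Then $F_0'(0)=1$ and $s\leq F_0^{-1}(s)\leq s+C$. We set
\[
T:=F_0^{-1}(d)+1,\qquad\text{so that}\qquad d+1\leq T\leq d+C.
\]

A function $\varphi$ with future timelike gradient has \emph{lapse} $N:=1/|\nabla\varphi|$ and unit normal $\nu:=N\,\nabla\varphi$. From now on $h$, $K$, and $H$ refer to its level sets, and $\rD$ is the $h$-gradient along them. We abbreviate $\gamma(N)$ by $\gamma$.

\begin{proposition}[Existence]\label{Pr:Existence}
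There is a smooth function $\varphi\colon W\to[0,T]$ with future timelike gradient and $N<1/\beta$ such that $\varphi=0$ on $S$, $\varphi=T$ on $\Sigma$, and
\begin{equation}\label{Eq:PDE}
\dv(\gamma\,\nu)=\gamma\,H+\nu(\gamma)=n.
\end{equation}
\end{proposition}

\begin{proof}
Give $M\times\R$ the metric $g-\rd\zeta^2$. The graph $\{\varphi=\beta\zeta\}$ is spacelike precisely if $|\nabla\varphi|>\beta$. Its mean curvature is then $\dv((1-\beta^2N^2)^{-1/2}\,\nu)$. So we seek a graph of constant mean curvature $H_1$.

\textbf{Step 1. A spanning graph.} Let $\tau:=l(S,\cdot)$ and $\sigma:=l(\cdot,\Sigma)$. The future timelike vectors of length at least $1$ form a convex set. By mollification and a partition of unity, $\tau$ and $\sigma$ are therefore uniformly approximated on $W$ by smooth functions $\tilde\tau$ and $\tilde\sigma$ such that $\nabla\tilde\tau$ and $-\nabla\tilde\sigma$ are future timelike of length at least $3/4$. We can arrange $\tilde\tau=\tau$ near $S$, $\tilde\sigma=\sigma$ near $\Sigma$, and $\tilde\tau+\tilde\sigma\leq d+1$. Then $t:=\tilde\tau/(\tilde\tau+\tilde\sigma)$ equals $0$ on $S$ and $1$ on $\Sigma$, and $T\,|\nabla t|\geq3/4>\beta$.

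The gradient flow of $t$ identifies $W$ with $[0,1]\times S$ and $g$ with $\alpha^2\,\rd t^2-h_t$. Extend this metric to $\R\times S$ so that it does not depend on $t$ for $t\leq-1$ and for $t\geq2$, and take the product with the $\zeta$-axis. Put $\zeta_1:=T/\beta$. The hypersurface $\hat S:=\{\zeta=\zeta_1t,\ 0\leq t\leq1\}$ is spacelike and acausal. Light rays in the $\zeta$-direction leave $[0,\zeta_1]$ within bounded time, so its domain of dependence is precompact.

\textbf{Step 2. Solving the Dirichlet problem.} Since $\max_\Sigma H<H_1<H_0$, there is a smooth function $f$ of $t$ which equals $H_1$ on $[0,1]$, exceeds the mean curvature of each level $\{t=t_0\}$ with $t_0\geq1$, and is smaller than that of each level with $t_0\leq0$. Theorem~\ref{Th:BG} gives a hypersurface $\{t=v(p,\zeta)\}$ over $S\times[0,\zeta_1]$ with mean curvature $f$, where $v(\cdot,0)=0$ and $v(\cdot,\zeta_1)=1$. At an interior maximum of $v$, its mean curvature is at most that of the level it touches, and conversely at a minimum. Thus $0<v<1$ in the interior, and the mean curvature is $H_1$.

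\textbf{Step 3. Monotonicity.} We use the sliding method \cite{BN}. For $0<s<\zeta_1$, the function $v(p,\zeta+s)$ solves the same elliptic equation on $S\times[0,\zeta_1-s]$ and exceeds $v$ on the boundary. It exceeds $v$ everywhere if $s$ is close to $\zeta_1$, hence for every $s$ by the strong maximum principle. Thus $\partial_\zeta v\geq0$. As $\partial_\zeta v$ solves a linear elliptic equation, it is positive in the interior.

If $\partial_\zeta v$ vanished at a point with $\zeta=0$, then $\partial_\zeta^2v\geq0$ there, which gives $H_1\geq H_0$. If it vanished at a point with $\zeta=\zeta_1$, we would likewise get $H_1\leq\max_\Sigma H$. So $\partial_\zeta v>0$ everywhere, and $v(p,\varphi(t,p)/\beta)=t$ defines the desired function.
\end{proof}

\subsection{Steepness}
We now show $\varphi$ is $1$-steep in the sense of \cite{BM}. For a smooth function $F$ with $0<F'<1/\beta$, define
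\[
H_F:=\frac{1}{\gamma(F')}\,\Big[n-\gamma'(F')\,\frac{F''}{F'}\Big].
\]
Observe that $H_{F_0}=\bar H\circ F_0$.

\begin{lemma}[Touching]\label{Le:Touch}
Let a unit speed geodesic $c$ be normal to a level set of $\varphi$ at an interior point $x=c(s_0)$ of $W$. If $F(\varphi(c(s)))-s$ has a local maximum at $s_0$, then $H(x)\leq H_F(\varphi(x))$. At a local minimum, the reverse inequality holds.
\end{lemma}

\begin{proof}
The first derivative vanishes, so $N=F'$ at $x$. Since $\nabla^2\varphi(\nu,\nu)=\nu(1/N)$, the second derivative is $[F''-F'\nu(N)]/N^2$. At a maximum we get $\nu(N)\geq F''/F'$, and at a minimum the reverse. Insert this into \eqref{Eq:PDE}.
\end{proof}

\begin{proposition}[Steepness]\label{Pr:Steep}
We have $N\leq1$ on $W$. Consequently $\varphi(x')-\varphi(x)\geq l(x,x')$ for every $x,x'\in W$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The final slice.} For small $\eps>0$, let $F(t):=(1+\eps)\,t$, so that $H_F<n$. The function $l(\cdot,\Sigma)+F(\varphi)-F(T)$ is nonpositive on $S\cup\Sigma$. Suppose it has a positive maximum at $x$. A maximizer $c$ from $x$ to $\Sigma$ is then locally longest between the level set through $x$ and $\Sigma$. Lemma~\ref{Le:Focus} gives $H(x)\geq n$. On the other hand, $F(\varphi(c(s)))-s$ has a local maximum at $x$, so $H(x)<n$. This is a contradiction. Letting $\eps\to0$, we obtain $\varphi\leq T-l(\cdot,\Sigma)$. Thus $N\leq1$ on $\Sigma$.

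\textbf{Step 2. The initial slice.} The function $l(S,\cdot)-F_0(\varphi)$ is nonpositive on $S\cup\Sigma$. Suppose it has a positive maximum at $x$, and let $r:=l(S,x)>F_0(\varphi(x))$. Apply both lemmas to a maximizer from $S$ to $x$. They give
\[
\bar H(r)\geq H(x)\geq\bar H(F_0(\varphi(x)))>\bar H(r),
\]
which is impossible. Hence $F_0(\varphi)\geq l(S,\cdot)$, and $N\leq1$ on $S$.

\textbf{Step 3. The interior.} For small $\eps>0$, let $F$ solve $H_F=n+\eps$ with $F'(T)=1+\eps$. In terms of $y=\gamma(F')$, this is the ODE $y'=F'\,[n-(n+\eps)\,y]$. The solution exists on $[0,T]$, satisfies $F'>1$, and $F'\to1$ uniformly as $\eps\to0$.

Suppose $l(x,x')-F(\varphi(x'))+F(\varphi(x))$ has a positive maximum on the compact set of causally ordered pairs in $W$. Then $x\ll x'$. Let $c$ be a maximizer between them, of length $r$. If an endpoint of $c$ lay in $S\cup\Sigma$, then $F\circ\varphi$ would grow at a rate larger than $1$ along $c$ there, by the first two steps. Shortening $c$ would increase the maximum. So both endpoints are interior, and $c$ is locally longest between the level sets through them. Lemma~\ref{Le:Touch} gives $H(x)\leq n+\eps\leq H(x')$. By Lemma~\ref{Le:Focus}, $\eps\leq\e^{-2r}\eps$, a contradiction. Hence $F\circ\varphi$ is $1$-steep, i.e.~$N\leq F'(\varphi)$. Let $\eps\to0$.
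\end{proof}

\section{Decay estimates}\label{Sec:Decay}

\subsection{Flux}
The flow of $N\nu$ identifies $W$ with $[0,T]\times S$ in such a way that $\varphi$ becomes the first coordinate $t$. Let $\mathsf j_t\,\rd A$ be the area measure of $\{\varphi=t\}$, where $\rd A$ refers to $S$. Then $\rd\vol=N\,\mathsf j\,\rd t\,\rd A$ and $\partial_t\mathsf j=NH\,\mathsf j$. Equation \eqref{Eq:PDE} becomes $\partial_t(\gamma\,\mathsf j)=nN\,\mathsf j$. Hence $\mathsf p:=\e^{-nt}\,\gamma\,\mathsf j$ satisfies
\begin{equation}\label{Eq:Flux}
-n\,\mathsf p\leq\partial_t\mathsf p=-n\,\e^{-nt}\,(\gamma-N)\,\mathsf j\leq0,\qquad\mathsf p\leq1.
\end{equation}
In particular, for every $0\leq t\leq t'\leq T$,
\begin{equation}\label{Eq:VolUpper}
\vol[t\leq\varphi\leq t']\leq\int_{\{t\leq\varphi\leq t'\}}\frac{\rd\vol}{N}\leq C\,(\e^{nt'}-\e^{nt}).
\end{equation}
Also $n\,\vol[W]=\int_\Sigma\gamma\,\rd A-\int_S\gamma\,\rd A$. With Lemma~\ref{Le:Area}, we conclude
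\begin{equation}\label{Eq:Vol}
\e^{nd}/C\leq\vol[W]\leq C\,\e^{nd}.
\end{equation}

\subsection{A Bochner formula}
Consider the nonnegative function
\[
\cB:=\Big[1+\frac1n\Big]\,\nu(\gamma)^2+\frac{2\,\gamma\,\gamma'}{N}\,|\rD N|^2+\gamma^2\,|\mathring K|^2+\gamma^2\,[\Ric(\nu,\nu)+n].
\]

\begin{proposition}[Exponential decay]\label{Pr:Decay}
There is $\kappa>0$, independent of $j$, such that every $0\leq t\leq T$ and every $0<\theta<1$ satisfy
\begin{align}
\int_{\{t\leq\varphi\leq t+1\}}\frac{1-N}{N}\,\rd\vol&\leq C\,\e^{(n-\kappa)t},\label{Eq:DecayN}\\
\int_{\{t\leq\varphi\leq\min\{t+1,\,T-\theta\}\}}\cB\,\rd\vol&\leq C_\theta\,\e^{(n-2\kappa)t}.\label{Eq:DecayB}
\end{align}
\end{proposition}

\begin{proof}
The field $X:=\gamma\,\nu$ has constant divergence, so $\dv(\nabla_XX)=\tr(\nabla X\circ\nabla X)+\Ric(X,X)$. For $e$ tangent to a level set,
\[
\nabla_\nu X=\nu(\gamma)\,\nu+\gamma\,\rD\log N,\qquad\nabla_eX=e(\gamma)\,\nu+\gamma\,K(e).
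\]
Using $|K|^2=|\mathring K|^2+H^2/n$ and $\gamma H=n-\nu(\gamma)$, we obtain
\begin{equation}\label{Eq:Bochner}
\dv(\nabla_XX)=\cB-2\,\nu(\gamma)+n\,(1-\gamma^2).
\end{equation}

Define $\Psi_1:=\int_N^1\gamma'(s)\,s^{-1}\,\rd s$ and $\Psi_2:=-\log\gamma$. Both functions, as well as $1-\gamma^2$, are comparable to $1-N$. Moreover
\[
\rd\varphi(\nabla_XX)=-X(\Psi_1),\qquad\nu(\gamma)=-X(\Psi_2),\qquad\rho:=X(\varphi)=\gamma/N\geq1.
\]
For small $\kappa>0$, let $\omega:=n/2-\kappa$ and $\chi(t):=(\e^{-\omega t}-\e^{-\omega T})^2$. Then $\chi(T)=\chi'(T)=0$. If $2\kappa\leq\omega$, a direct computation shows on $[0,T]$ that
\[
\chi'\leq0,\qquad\chi''\geq2\,\omega^2\,\e^{-2\omega t},\qquad\chi'+n\,\chi\leq2\,\kappa\,\chi,\qquad\chi''+n\,\chi'\geq-2\,n\,\kappa\,\chi.
\]

Multiply \eqref{Eq:Bochner} by $\chi(\varphi)$. Integrate by parts twice on its left-hand side and once in the term $\nu(\gamma)$, using $\dv X=n$. No boundary terms arise on $\Sigma$. Those on $S$ are bounded independently of $j$, since $\nu(\gamma)=n-\gamma H_0$ there. We get
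\begin{align*}
\int_W\chi\,\cB\,\rd\vol&\leq C+\int_W\big[-\Psi_1\,(\chi''\rho+n\chi')+2\,\Psi_2\,(\chi'\rho+n\chi)-n\,\chi\,(1-\gamma^2)\big]\,\rd\vol\\
&\leq C-\int_W\chi''\,\Psi_1\,(\rho-1)\,\rd\vol+\int_W\chi\,\big[2n\kappa\,\Psi_1+4\kappa\,\Psi_2-n\,(1-\gamma^2)\big]\,\rd\vol.
\end{align*}
The last integrand is nonpositive if $\kappa$ is small, depending only on $n$ and $\beta$. Since $\rho-1$ is comparable to $(1-N)/N$, it follows that
\[
\int_W\chi(\varphi)\,\cB\,\rd\vol+\int_W\e^{-(n-2\kappa)\varphi}\,\frac{(1-N)^2}{N}\,\rd\vol\leq C.
\]
The first term gives \eqref{Eq:DecayB}. The second gives \eqref{Eq:DecayN} by the Cauchy--Schwarz inequality and \eqref{Eq:VolUpper}.
\end{proof}

\subsection{Conformal time}
We define the conformal time, its generator, and the conformal volume by
\[
\eta:=\e^{-\varphi},\qquad Z:=\e^{\varphi}N\,\nu,\qquad\m:=\eta^{n+1}\,\vol.
\]
Since $Z(\eta)=-1$, the flow $\Phi_s$ of $-Z$ moves events to the past and increases $\eta$ by $s$. It is defined on $\{\eta\leq1-s\}$. In the above coordinates, $\rd\m=(N/\gamma)\,\mathsf p\,\rd\eta\,\rd A$. We compare $\m$ with the \emph{$\Phi_s$-invariant} measure $\rd\n:=\mathsf p_T\,\rd\eta\,\rd A$, where $\mathsf p_T$ is the value of $\mathsf p$ at $t=T$.

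\begin{corollary}[Almost invariant volume]\label{Cor:Measure}
We have $\n\leq N^{-1}\,\m$ and $\m\leq\e^{n(T-\varphi)}\,\n$. For every $0<s\leq1$,
\[
|\m-\n|\,[\eta\leq s]\leq C\,s^{1+\kappa}.
\]
\end{corollary}

\begin{proof}
The first two claims follow from \eqref{Eq:Flux} and $N\leq\gamma\leq1$. By \eqref{Eq:Flux} and \eqref{Eq:DecayN},
\begin{gather*}
\int_S(\mathsf p_t-\mathsf p_T)\,\rd A=n\int_{\{\varphi\geq t\}}\e^{-n\varphi}\,\frac{\gamma-N}{N}\,\rd\vol\leq C\,\e^{-\kappa t},\\
\int_{\{\eta\leq s\}}\Big[1-\frac N\gamma\Big]\,\mathsf p\,\rd\eta\,\rd A=\int_{\{\eta\leq s\}}\frac{\gamma-N}{N}\,\rd\m\leq C\,s^{1+\kappa}.
\end{gather*}
Integrate the first estimate in $\eta=\e^{-t}$ and add the second.
\end{proof}

Finally, the deviation from de Sitter geometry is measured by the \emph{defect}
\[
\cE:=|\nu(N)|+|\rD N|+|N K-h|+1-N.
\]
Given $\Gamma\geq1$, equation \eqref{Eq:PDE} shows $\cE\leq C_\Gamma\,(\sqrt{\cB}+1-N)$ on $\{N\geq1/\Gamma\}$. Thus Proposition~\ref{Pr:Decay} and \eqref{Eq:VolUpper} imply, for $\varrho\geq\e^{\theta-T}$,
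\begin{equation}\label{Eq:Defect}
\int_{\{\varrho\leq\eta\leq2\varrho,\ N\geq1/\Gamma\}}\cE\,\rd\vol\leq C_{\Gamma,\theta}\,\varrho^{\kappa-n}.
\end{equation}

\section{Almost invariance of the time separation}\label{Sec:Invariance}

\subsection{Segment inequality}
Let $UW$ be the bundle of future unit timelike vectors over $W$. Its Liouville measure $\mathcal L$ is the product of $\vol$ with the hyperbolic volume on the fibers. It is preserved by the geodesic flow. For $x\ll x'$ in $W$, we write $c\colon[0,L]\to W$ for a unit speed maximizer from $x$ to $x'$ and $\dot\varphi:=(\varphi\circ c)'$.

\begin{lemma}[Weighted segment inequality]\label{Le:Segment}
Let $\mathcal F\geq0$ be a Borel function on $UW$. Let $P$ be the set of pairs $x\ll x'$ in $W$ with $\varphi(x')-\varphi(x)\leq\delta$. Then
\[
\iint_P\dot\varphi(0)\,\dot\varphi(L)\int_0^L\mathcal F(\dot c(s))\,\rd s\,\rd\vol(x)\,\rd\vol(x')\leq\delta^2\sinh^n(\delta)\int_{UW}\mathcal F\,\rd\mathcal L.
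\]
\end{lemma}

\begin{proof}
By steepness, $L\leq\delta$. In polar coordinates about $x$, the measure $\vol\otimes\vol$ on $P$ is thus dominated by $\sinh^n(\delta)\,\rd\mathcal L(\dot c(0))\,\rd L$. By Liouville's theorem, we may replace the variables $(\dot c(0),s,L)$ by $w:=\dot c(s)$, $s_-:=-s$, and $s_+:=L-s$. For fixed $w$, consider the geodesic with initial velocity $w$. We have to integrate $\dot\varphi(s_-)\,\dot\varphi(s_+)$ over parameters $s_-<0<s_+$ between which $\varphi$ increases by at most $\delta$. This integral is at most $\delta^2$.
\end{proof}

The weights matter: they allow for geodesics with arbitrarily large boosts at their endpoints.

\subsection{Following pairs of events}
Fix $0<\theta<1$ and $A>2$. Constants may now depend on both. We define the late scale, the late region, and the rescaled version of \eqref{Eq:Interval} by
\[
\lambda:=\e^{\theta-T},\qquad\sL:=\{\lambda\leq\eta\leq A\lambda\},\qquad q(x,x'):=\frac{2\,\eta(x)\,\eta(x')}{\lambda^2}\,[\cosh l_+(x,x')-1].
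\]
By steepness, $q(x,x')\leq\lambda^{-2}\,[\eta(x)-\eta(x')]^2$. Hence $q\leq A^2$ on $\Phi_s(\sL)^2$ for every $s$.

\begin{proposition}[Almost invariance]\label{Pr:Invariance}
There is a continuous, strictly increasing function $\Theta$ on $[0,\infty)$ with $\Theta(0)=0$, independent of $j$, such that every $0\leq s\leq1-A\lambda$ satisfies
\[
\iint_{\sL^2}\big|\Theta(q(\Phi_sx,\Phi_sx'))-\Theta(q(x,x'))\big|\,\rd\n(x)\,\rd\n(x')\leq\lambda^{n+2}\,(s+A\lambda)^\kappa.
\]
\end{proposition}

The integral runs over all pairs, whether or not they are close in any sense. So the flow neither creates nor destroys a significant amount of causal relations.

\begin{proof}
It suffices to prove the estimate for $\Theta_\eps(q):=(q-\eps)_+$ with an additional constant $C_\eps$. Then $\Theta:=\sum_i2^{-i}\,(1+C_{1/i})^{-1}\,\Theta_{1/i}$ has the required properties. So fix $\eps>0$, on which constants may depend.

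Given $\varrho\geq\lambda$, let $P_\varrho$ be the set of pairs in $W$ with
\[
\varrho\leq\eta(x')\leq2\varrho,\qquad\eta(x)-\eta(x')\leq A\lambda,\qquad q(x,x')\geq\eps.
\]
Put $\delta:=\lambda/\varrho\leq1$. For such a pair, $\eta$ lies between $\varrho$ and $(A+2)\,\varrho$ along $c$, and
\begin{equation}\label{Eq:Length}
\delta/C\leq L\leq\varphi(x')-\varphi(x)\leq A\,\delta.
\end{equation}

\textbf{Step 1. First variation.} Along $c$, write $\dot c=E\,\nu+e$ with $e$ tangent to the level sets, so that $|e|_h^2=E^2-1$ and $\dot\varphi=E/N\geq1$. Set $u:=\e^{\varphi}$ and $\pi:=g(Z,\dot c)=uNE$. Since $\nabla_\nu\nu=\rD\log N$, we have $g(\nabla_{\dot c}(N\nu),\dot c)=E^2\,\nu(N)-NK(e,e)$. Therefore
\begin{equation}\label{Eq:ODE}
\dot\pi=u\,\big[1+E^2\,\nu(N)-(NK-h)(e,e)\big],\qquad\dot u=\pi/N^2,\qquad|\dot N|\leq E\,\cE.
\end{equation}

Move both endpoints with the flow of $Z$. Then $L$ is locally Lipschitz in the flow parameter. Wherever it is differentiable, its derivative is $\pi(L)-\pi(0)$ by the first variation formula. As $Z(\varphi)=u$, the derivative of $\log q$ is
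\begin{equation}\label{Eq:Zq}
Z\log q=\coth(L/2)\,[\pi(L)-\pi(0)]-u(0)-u(L).
\end{equation}
Let $k(s):=\cosh(s-L/2)/\cosh(L/2)$. Since $\ddot k=k$, integrating the derivative of $k\pi-\dot ku$ turns \eqref{Eq:Zq} into
\begin{equation}\label{Eq:Zq2}
Z\log q=\coth(L/2)\int_0^L\big[k\,(\dot\pi-u)+\dot k\,(\pi-\dot u)\big]\,\rd s.
\end{equation}
Here $|k|\leq1$ and $|\dot k|\leq1$.

\textbf{Step 2. A pointwise bound.} By \eqref{Eq:Length}, $\dot\varphi\leq\Gamma_0$ at some point of $c$, for a constant $\Gamma_0$. Put $\Gamma:=\e^{A+2}\,\Gamma_0$ and
\[
\mathsf m:=\int_0^L\cE\,1_{\{\dot\varphi\leq\Gamma\}}\,\rd s.
\]
Where $\dot\varphi\leq\Gamma$, we have $E\leq\Gamma$ and $N\geq1/\Gamma$. Differentiating $\dot\varphi=\pi/(uN^2)$ and using \eqref{Eq:ODE} gives $|(\log\dot\varphi)'|\leq\dot\varphi+C_1\,\cE$ there, with a constant $C_1$.

Assume first $C_1\mathsf m\leq1$. By a continuity argument, $\dot\varphi\leq\e^{A+1}\,\Gamma_0<\Gamma$ on all of $c$. Then \eqref{Eq:ODE} bounds the integrand in \eqref{Eq:Zq2} by $C\,u\,\cE$, and $|Z\log q|\leq C\,\mathsf m/(\varrho\,\delta)$. If instead $C_1\mathsf m>1$, we use \eqref{Eq:Zq} and $\pi\leq E/\varrho$. In both cases,
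\begin{equation}\label{Eq:Pointwise}
|Zq|\leq\frac{C}{\varrho\,\delta}\,E(0)\,E(L)\,\mathsf m.
\end{equation}

\textbf{Step 3. Integration over pairs.} By Corollary~\ref{Cor:Measure}, $E\,\rd\n\leq C\,\varrho^{n+1}\,\dot\varphi\,\rd\vol$ at both endpoints. Apply Lemma~\ref{Le:Segment} to the function $\mathcal F$ which equals $\cE$ on those $w\in UW$ with $\rd\varphi(w)\leq\Gamma$ and $\varrho\leq\eta\leq(A+2)\,\varrho$, and vanishes otherwise. In each fiber, these vectors form a set of bounded volume, which is empty if $N<1/\Gamma$. With \eqref{Eq:Defect}, we obtain
\[
\iint_{P_\varrho}|Zq|\,\rd\n\,\rd\n\leq\frac{C}{\varrho\,\delta}\,\varrho^{2n+2}\,\delta^{n+2}\,\varrho^{\kappa-n}=C\,\lambda^{n+1}\,\varrho^{\kappa}.
\]

\textbf{Step 4. Integration in time.} The function $\Theta_\eps(q)$ is absolutely continuous along the flow. A given pair belongs to $\Phi_{s'}(\sL)^2$ only for $s'$ in an interval of length at most $A\lambda$. By invariance of $\n$ and Fubini's theorem, the integral in question is at most $A\lambda$ times the sum of the above integrals over $\varrho=2^i\lambda\leq s+A\lambda$. This geometric series gives the claim.
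\end{proof}

\section{Convergence to de Sitter spacetime}\label{Sec:Convergence}

We keep $\theta$, $A$, $\lambda$, and $\sL$ from the previous section. All limits are taken as $j\to\infty$, so that $\lambda\to0$.

\subsection{Minkowskian charts at early times}
Let $B_R\subset\R^{1+n}$ be the Euclidean ball of radius $R$ about the origin. The metric $g$ is smooth, but $\varphi$ depends on $j$. We have to show $\varphi$ is almost affine at scale $\lambda$ around most early events.

\begin{proposition}[Early charts]\label{Pr:Charts}
There are numbers $s_j\to0$ with $s_j/\lambda\to\infty$ and $R_j\to\infty$ such that, with $\Phi:=\Phi_{s_j}$, there are Borel sets $\mathcal G\subset\Phi(\sL)$ and a Borel family of smooth embeddings $\psi_y\colon B_{R_j}\to W$ with $\psi_y(0)=y$, where $y\in\mathcal G$, having the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item We have $\m[\Phi(\sL)\setminus\mathcal G]+|\m-\n|\,[\Phi(\sL)]=\mathrm{o}(\lambda)$.
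\item Uniformly in $y\in\mathcal G$ and on bounded sets of $w=(w^0,\vec w)$,
\[
\frac{\eta(y)^2}{\lambda^2}\,\psi_y^*g\to(\rd w^0)^2-|\rd\vec w|^2,\qquad\frac{\eta(\psi_y(w))-\eta(y)}{\lambda}\to w^0.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a small $\varsigma>0$ for now and let $\mathsf E:=\{\varsigma\leq\eta\leq3\varsigma\}$. In the first two steps, constants may depend on $\varsigma$.

\textbf{Step 1. Tightness.} We claim that for every $\delta>0$ there is a compact set $\mathcal K$ of future timelike covectors, independent of $j$, with $\rd\varphi(y)\in\mathcal K$ for all $y\in\mathsf E$ outside a set of volume $\delta$.

By steepness, $\mathsf E$ lies in $J^+(S)\cap\{l(S,\cdot)\leq-\log\varsigma\}$, a fixed set of finite volume. So it suffices to consider points of a fixed compact set. Let $Y$ be a smooth, compactly supported, future causal vector field which is timelike on that set. Extend $\tilde\varphi:=\min\{\varphi,-\log\varsigma\}$ by constants outside $W$. Then $Y(\tilde\varphi)\geq0$ and $\int Y(\tilde\varphi)\,\rd\vol=-\int\tilde\varphi\dv Y\,\rd\vol\leq C$. By Markov's inequality, $\rd\varphi(Y)$ is bounded outside a set of small volume. Together with $|\nabla\varphi|\geq1$, this proves the claim.

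\textbf{Step 2. Almost affinity.} Fix an auxiliary complete Riemannian metric with exponential map $\Exp$, and use it for norms and Hessians in this step. Let $\mathcal K'$ be a compact neighborhood of $\mathcal K$ consisting of timelike covectors. Let $G$ equal the norm of the Hessian of $\varphi$ on $\{\rd\varphi\in\mathcal K',\ \eta\geq\varsigma/2\}$ and vanish elsewhere. On this set $G\leq C\,(1+\cE)$, so $\int G\,\rd\vol\leq C$ by \eqref{Eq:Defect}. Given any $R$, Liouville's theorem for the auxiliary metric yields
\[
\int\!\!\int_{\{|w|\leq2R\}}\int_0^1G(\Exp_y(s\lambda w))\,\rd s\,\rd w\,\rd\vol(y)\leq C.
\]
Hence, for all $y$ outside a set of volume $\mathrm{O}(\lambda^{1/4})$, the innermost integral is at most $\lambda^{-1/2}$ for all $w$ outside a set of measure $\lambda^{1/4}$.

Take such $y$ and $w$, with $y\in\mathsf E$ and $\rd\varphi(y)\in\mathcal K$. As long as the curve $s\mapsto\Exp_y(s\lambda w)$ stays in $\{\rd\varphi\in\mathcal K',\ \eta\geq\varsigma/2\}$, the covector $\rd\varphi$ varies by $\mathrm{O}(\lambda^{1/2})$ along it. So the curve never leaves this set, and
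\begin{equation}\label{Eq:Affine}
\varphi(\Exp_y(\lambda w))=\varphi(y)+\lambda\,\rd\varphi(w)+\mathrm{o}(\lambda).
\end{equation}
Every $w$ with $|w|\leq R$ has such vectors within distance $\mathrm{o}(1)$ whose images lie in the causal past and in the causal future of $\Exp_y(\lambda w)$, respectively. As $\varphi$ is a time function, \eqref{Eq:Affine} holds uniformly for all $|w|\leq R$.

\textbf{Step 3. Conclusion.} Choose a Borel family of linear isometries $e_y\colon\R^{1,n}\to T_yM$ with $e_y(1,0)=-\nu(y)$. Set
\[
\psi_y(w):=\Exp_y\big(\lambda\,\eta(y)^{-1}\,e_yw\big).
\]
For $\rd\varphi(y)\in\mathcal K$, the frames $e_y$ range over a compact set. Hence the first limit in (ii) holds by continuity of $g$. By \eqref{Eq:Affine}, the second holds with $w^0/N(y)$ in place of $w^0$. Since $\delta$ was arbitrary, for fixed $\varsigma$, any fixed ball, and any fixed accuracy, the volume of the exceptional $y\in\mathsf E$ tends to zero. Moreover, \eqref{Eq:DecayN} gives $\m[\mathsf E\cap\{N<1-\varsigma^{\kappa/2}\}]\leq C\,\varsigma^{1+\kappa/2}$ with $C$ independent of $\varsigma$.

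Now let $\varsigma=\varsigma_j\to0$ and $R_j\to\infty$ sufficiently slowly. Then (ii) holds on $\mathsf E$ outside a set of $\m$-measure $\mathrm{o}(\varsigma_j)$. Also $|\m-\n|\,[\mathsf E]=\mathrm{o}(\varsigma_j)$ by Corollary~\ref{Cor:Measure}. Each point lies in $\Phi_s(\sL)$ for a set of $s$ of length at most $A\lambda$. Averaging over $s\in[\varsigma_j,2\varsigma_j]$, we find $s_j$ satisfying (i).
\end{proof}

\begin{corollary}[Properties of the charts]\label{Cor:Charts}
For fixed $R,R'>0$, the following hold uniformly in $y\in\mathcal G$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item \textnormal{\textbf{Confinement.}} A causal curve which meets $\psi_y(B_R)$, and along which $\eta$ varies by at most $R'\lambda$, stays in $\psi_y(B_{R+2R'})$.
\item \textnormal{\textbf{Flatness.}} On $B_R$, the function $q(\psi_y\cdot,\psi_y\cdot)$ converges uniformly to the square of the Minkowskian $l_+$, and the density of $\lambda^{-n-1}\,\psi_y^*\m$ converges uniformly to $1$.
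\item \textnormal{\textbf{Bounded overlap.}} Every Borel measure $\mu$ on $W$ satisfies
\[
\int_{\mathcal G}\mu[\psi_y(B_R)]\,\rd\m(y)\leq C_R\,\lambda^{n+1}\,\mu[W].
\]
\end{enumerate}
\end{corollary}

\begin{proof}
In the chart, the light cones are almost Minkowskian and $w^0$ is uniformly close to the monotone quantity $(\eta-\eta(y))/\lambda$. This gives (i). In particular, $l$ can be computed inside the chart. Since $\lambda/\eta(y)\to0$, item (ii) follows.

For (iii), let $x\in\psi_y(B_R)\cap\psi_{y'}(B_R)$. The point $\psi_{y'}(3R,0)$ lies in the causal past of both $x$ and $y'$, and $\eta$ differs by at most $5R\lambda$ between these points. Applying (i) twice gives $y'\in\psi_y(B_{21R})$. By (ii), the set of all $y'\in\mathcal G$ with $x\in\psi_{y'}(B_R)$ has $\m$-measure at most $C_R\,\lambda^{n+1}$. Fubini's theorem concludes the proof.
\end{proof}

\subsection{Main result}

\begin{theorem}[Cosmic no-hair]\label{Th:Main}
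Under Hypothesis~\ref{Hyp}, there are $C,\kappa>0$ such that the following hold for large $j$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item \textnormal{\textbf{Volume growth.}} We have $\e^{nd_j}/C\leq\vol[W_j]\leq C\,\e^{nd_j}$.
\item \textnormal{\textbf{No hair.}} For every $r,\eps>0$, there are Borel sets $G_j\subset W_j$ with $\vol[G_j]/\vol[W_j]\to1$ such that every $z\in G_j$ is the future tip of a causal diamond which is $\eps$-close to $\sD_r$.
\item \textnormal{\textbf{Isotropization and dilution.}} These sets can be chosen to lie in a region foliated by slices which satisfy
\[
|H-n|+|\mathring K|+|\nabla_\nu\nu|_h+\big[\Ric(\nu,\nu)+n\big]\leq\e^{-\kappa d_j/3}\quad\text{on }G_j.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Item (i) is \eqref{Eq:Vol}. For the rest, fix $0<\theta<1$ and $A_0>2$, let $A:=\e^rA_0+2$, and put
\[
\sL':=\{(1+\theta)\,\lambda\leq\eta\leq A_0\lambda\}\subset\sL.
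\]
By \eqref{Eq:VolUpper} and \eqref{Eq:Vol}, the relative volume of $W\setminus\sL'$ is at most a fixed multiple of $\theta+A_0^{-n}$. We will find suitable sets $G_j\subset\sL'$ with $\m[\sL'\setminus G_j]=\mathrm{o}(\lambda)$, i.e.~$\vol[\sL'\setminus G_j]=\mathrm{o}(\e^{nT})$. Letting $\theta\to0$ and $A_0\to\infty$ slowly then proves the theorem.

By Proposition~\ref{Pr:Decay}, $\cB\leq\e^{-\kappa T}$ and $1-N\leq\e^{-\kappa T/2}$ on $\sL'$ outside a set of volume $\mathrm{o}(\e^{nT})$. With \eqref{Eq:PDE}, this gives (iii). It remains to prove (ii).

\textbf{Step 1. Choice of events.} Let $\Delta(x,x'):=|\Theta(q(\Phi x,\Phi x'))-\Theta(q(x,x'))|$. Given $\eps_j>0$, call $x\in\sL$ \emph{tame} if
\[
\int_\sL[\Delta(x,x')+\Delta(x',x)]\,\rd\n(x')\leq\eps_j\,\lambda^{n+1}.
\]
By Proposition~\ref{Pr:Invariance}, we can choose $\eps_j\to0$ such that the points of $\sL$ which are not tame have $\n$-measure $\mathrm{o}(\lambda)$. Let $\mu$ be the sum of three measures on $\Phi(\sL)$: the restriction of $|\m-\n|$, the image under $\Phi$ of $|\m-\n|$ restricted to $\sL$, and the image under $\Phi$ of $\n$ restricted to the points which are not tame. By Corollary~\ref{Cor:Measure} and Proposition~\ref{Pr:Charts}, its mass is $\mathrm{o}(\lambda)$.

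Let $G_j$ consist of all tame $z\in\sL'$ such that $y:=\Phi z$ lies in $\mathcal G$ and
\begin{equation}\label{Eq:mu}
\mu[\psi_y(B_{4A})]\leq\eps_j'\,\lambda^{n+1}.
\end{equation}
If $\eps_j'\to0$ slowly enough, Corollary~\ref{Cor:Charts} and the invariance of $\n$ show $\m[\sL'\setminus G_j]=\mathrm{o}(\lambda)$.

It suffices to prove that every sequence $z_j\in G_j$ has a subsequence along which the conclusion of (ii) holds. We may thus assume $a_j:=\eta(z_j)/\lambda$ converges to some $a_*\in[1+\theta,A_0]$.

\textbf{Step 2. The comparison map.} On the set
\[
\Omega:=\{(a,\xi)\in\dS:1+\theta/4\leq a\leq A-1,\ |\xi|\leq2A\},
\]
define the embedding $F_j(a,\xi):=\Phi^{-1}\psi_{\Phi z_j}(a-a_j,\xi)$. By Proposition~\ref{Pr:Charts}, $\eta\circ F_j/\lambda\to a$ uniformly. So $F_j$ is well-defined, takes values in $\sL$, and maps $(a_j,0)$ to $z_j$.

By \eqref{Eq:mu} and Corollary~\ref{Cor:Charts}, both $\lambda^{-n-1}F_j^*\n$ and $\lambda^{-n-1}F_j^*\m$ converge to the Lebesgue measure in total variation. Hence
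\begin{equation}\label{Eq:TV}
F_j^*\vol\to a^{-n-1}\,\rd a\,\rd\xi=\vol_{\dS}\quad\text{in total variation on }\Omega.
\end{equation}
Let $\Omega_j$ be the set of $p\in\Omega$ such that $F_jp$ is tame. It contains $(a_j,0)$, and the measure of its complement tends to zero by \eqref{Eq:mu}. Corollary~\ref{Cor:Charts} shows $q(\Phi F_j\cdot,\Phi F_j\cdot)\to q_0$ uniformly. By tameness and \eqref{Eq:q0}, we obtain the following. If $p_j\in\Omega_j$ converges to $p$, then
\begin{equation}\label{Eq:InMeasure}
l_+(F_jp_j,F_j\cdot)\to l_+(p,\cdot)\quad\text{and}\quad l_+(F_j\cdot,F_jp_j)\to l_+(\cdot,p)\quad\text{in measure on }\Omega.
\end{equation}

\textbf{Step 3. Uniform convergence.} Let $p_j,p_j'\in\Omega_j$ converge to interior points $p,p'$ of $\Omega$. We claim
\begin{equation}\label{Eq:Uniform}
l_+(F_jp_j,F_jp_j')\to l_+(p,p'),
\end{equation}
and that $p\leq p'$ if $F_jp_j\leq F_jp_j'$ for infinitely many $j$.

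We argue along an arbitrary subsequence, refined so that \eqref{Eq:InMeasure} holds a.e.~for both $p_j$ and $p_j'$. If $p\ll p'$, choose a point $p''$ of convergence near the geodesic from $p$ to $p'$. The reverse triangle inequality through $F_jp''$ gives $\liminf l(F_jp_j,F_jp_j')\geq l(p,p'')+l(p'',p')$, which is arbitrarily close to $l(p,p')$.

Conversely, assume $F_jp_j\leq F_jp_j'$ along the subsequence. Choose a point $p''\gg p'$ of convergence. Then
\[
l_+(p,p'')=\lim l_+(F_jp_j,F_jp'')\geq\limsup l(F_jp_j,F_jp_j')+l(p',p'')>0.
\]
Letting $p''\to p'$ gives the upper bound in \eqref{Eq:Uniform} as well as $p\leq p'$. The claim follows.

\textbf{Step 4. The diamond.} Let $\sD$ be the diamond with tips $p^-:=(\e^ra_*,0)$ and $p^+:=(a_*,0)$. It is isometric to $\sD_r$ and lies in the interior of $\Omega$. Choose $p_j^-\in\Omega_j$ converging to $p^-$, and set $x_j:=F_jp_j^-$. By Step 3, the sets $F_j^{-1}(J(x_j,z_j))$ and $\sD$ differ by a set whose measure tends to zero.

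We claim $\vol[J(x_j,z_j)\setminus F_j(\Omega)]\to0$. Choose points of $\Omega_j$ converging to $(1+\theta/2,0)$, and let $z_j'$ be their images under $F_j$. By \eqref{Eq:Uniform}, $l(z_j,z_j')$ is bounded away from zero. Every $x\in J(x_j,z_j)$ lies in $\sL$ and therefore satisfies $q(x,z_j')\geq1/C$. If also $\Phi x\leq\Phi z_j'$, then Corollary~\ref{Cor:Charts} places $\Phi x$ in the chart, with $|\xi|\leq A$ and $a\in[a_*-\mathrm{o}(1),\e^ra_*+\mathrm{o}(1)]$. This means $x\in F_j(\Omega)$. So every $x\in J(x_j,z_j)\setminus F_j(\Omega)$ obeys $\Delta(x,z_j')\geq\Theta(1/C)$. As $z_j'$ is tame, these points have $\n$-measure $\mathrm{o}(\lambda^{n+1})$. The claim follows since $\vol\leq C\,\lambda^{-n-1}\,\n$ on $\sL$ by Corollary~\ref{Cor:Measure}.

Finally, let $\mathsf A_j$ be the set of $p\in\sD\cap\Omega_j$ with $F_jp\in J(x_j,z_j)$ at which the density of $F_j^*\vol$ relative to $\vol_{\dS}$ lies in $[\e^{-\eps},\e^{\eps}]$. By the above and \eqref{Eq:TV}, both $\sD\setminus\mathsf A_j$ and $J(x_j,z_j)\setminus F_j(\mathsf A_j)$ have volume tending to zero. By \eqref{Eq:Uniform}, the distortion of $l_+$ on $\mathsf A_j\cup\{p_j^-,(a_j,0)\}$ tends to zero. Replace the last two points by the tips $p^-$ and $p^+$, mapped to $x_j$ and $z_j$. We conclude that $J(x_j,z_j)$ is $\eps$-close to $\sD_r$ for large $j$.
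\end{proof}

\section{Applications}\label{Sec:Applications}

We now drop Hypothesis~\ref{Hyp} and derive it from completeness and topology. With our normalization of $\Lambda$, the weak energy condition for the matter reads
\begin{equation}\label{Eq:WEC}
\Ric(v,v)-\frac12\,\scal\geq\frac{n(n-1)}{2}\quad\text{for every unit timelike vector }v.
\end{equation}
By the Gauss equation, every slice then satisfies
\begin{equation}\label{Eq:Gauss}
\scal_h\geq n(n-1)+|K|^2-H^2\geq\frac{n-1}{n}\,(n^2-H^2).
\end{equation}
In particular, an expanding slice of negative scalar curvature has $H>n$.

\begin{theorem}[Complete universes]\label{Th:Complete}
Let $(M,g)$ be globally hyperbolic and future timelike geodesically complete, and assume \eqref{Eq:SEC} and \eqref{Eq:WEC}. Let $S$ be a slice with $H>n$ which admits no Riemannian metric of positive scalar curvature. Set $C_0:=\max_SH-n$. Then for every $R>0$ there is a slice $\Sigma\subset I^+(S)$ with
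\[
R\leq l(S,\Sigma)\leq R+1,\qquad n\leq H\leq n+C_0\,\e^{-2R}.
\]
Consequently, Hypothesis~\ref{Hyp} and the conclusions of Theorem~\ref{Th:Main} hold.
\end{theorem}

\begin{proof}
We work in $J^+(S)$ and write $\tau:=l(S,\cdot)$. By completeness, $\{\tau\leq R+1\}$ is a closed subset of the image of $[0,R+1]\times S$ under the normal exponential map, hence compact. Choose a slice $S'$ to its future. Choose a smooth function $f$ such that
\begin{itemize}
\item $f=n$ on $\{\tau\leq R\}$,
\item $n\leq f\leq n+C_0\,\e^{-2R}$ on $\{\tau\leq R+1\}$,
\item $f\geq n+C_0\,\e^{-2R}$ on $\{\tau\geq R+1\}$, and
\item $f$ exceeds the mean curvature of $S'$ on $S'$.
\end{itemize}
For small $\eps>0$, Theorem~\ref{Th:BG} gives a slice between $S$ and $S'$ with $H=f-\eps$. It is diffeomorphic to $S$. If it lay in $\{\tau\leq R\}$, it would have positive scalar curvature by \eqref{Eq:Gauss}. So its time separation from $S$ exceeds $R$.

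Letting $\eps\to0$ along a subsequence, we obtain a slice $\Sigma$ with $H=f$ and $d:=l(S,\Sigma)\geq R$. It does not touch $S$, since $f=n<H$ on $S$. By Lemma~\ref{Le:Focus}, $f\leq n+C_0\,\e^{-2d}$ at a point where $\tau=d$. This forces $d<R+1$, and the bounds on $H$ follow.
\end{proof}

\begin{example}[Necessity of a topological assumption]\label{Ex:Nariai}
Let $n=3$, and let $h_{\mathbf S^2}$ be the unit round metric. On $(0,\infty)\times\mathbf S^1\times\mathbf S^2$, consider the Nariai metric
\[
g=\rd t^2-\sinh^2(\sqrt3\,t)\,\rd x^2-\tfrac13\,h_{\mathbf S^2}.
\]
It is a globally hyperbolic, future complete vacuum solution with $\Lambda=3$. Its $t$-slices have mean curvature $\sqrt3\coth(\sqrt3\,t)$, which exceeds $3$ for small $t$. So all assumptions of Theorem~\ref{Th:Complete} hold except the topological one. Yet the volume grows only like $\e^{\sqrt3\,t}$, and the local geometry is the same product at every event.
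\end{example}

\begin{thebibliography}{99}

\bibitem{AG} L.~Andersson and G.~J.~Galloway, \emph{dS/CFT and spacetime topology}, Adv. Theor. Math. Phys. \textbf{6} (2002), 307--327.

\bibitem{AR} H.~Andr\'easson and H.~Ringstr\"om, \emph{Proof of the cosmic no-hair conjecture in the $\mathbf T^3$-Gowdy symmetric Einstein--Vlasov setting}, J. Eur. Math. Soc. \textbf{18} (2016), 1565--1650.

\bibitem{Bar84} R.~Bartnik, \emph{Existence of maximal surfaces in asymptotically flat spacetimes}, Comm. Math. Phys. \textbf{94} (1984), 155--175.

\bibitem{Bar88} R.~Bartnik, \emph{Regularity of variational maximal surfaces}, Acta Math. \textbf{161} (1988), 145--181.

\bibitem{BEE} J.~K.~Beem, P.~E.~Ehrlich, and K.~L.~Easley, \emph{Global Lorentzian geometry}, 2nd ed., Marcel Dekker, 1996.

\bibitem{BN} H.~Berestycki and L.~Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. \textbf{22} (1991), 1--37.

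\bibitem{BGMOS} M.~Braun, N.~Gigli, R.~J.~McCann, A.~Ohanyan, and C.~S\"amann, \emph{An elliptic proof of the splitting theorems from Lorentzian geometry}, arXiv:2410.12632.

\bibitem{BM} M.~Braun and R.~J.~McCann, \emph{Causal convergence conditions through variable timelike Ricci curvature bounds}, arXiv preprint, 2023.

\bibitem{CM} F.~Cavalletti and A.~Mondino, \emph{Optimal transport in Lorentzian synthetic spaces, synthetic timelike Ricci curvature lower bounds and applications}, Camb. J. Math. \textbf{12} (2024), 417--534.

\bibitem{CC} J.~Cheeger and T.~H.~Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996), 189--237.

\bibitem{Col} T.~H.~Colding, \emph{Shape of manifolds with positive Ricci curvature}, Invent. Math. \textbf{124} (1996), 175--191.

\bibitem{CN} T.~H.~Colding and A.~Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. \textbf{176} (2012), 1173--1229.

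\bibitem{CHSV} P.~Creminelli, O.~Hershkovits, L.~Senatore, and A.~Vasy, \emph{A de Sitter no-hair theorem for 3+1d cosmologies with isometry group forming 2-dimensional orbits}, Adv. Math. \textbf{434} (2023).

\bibitem{CSV} P.~Creminelli, L.~Senatore, and A.~Vasy, \emph{Asymptotic behavior of cosmologies with $\Lambda>0$ in $2+1$ dimensions}, Comm. Math. Phys. \textbf{376} (2020), 1155--1170.

\bibitem{CDL} G.~Crippa and C.~De~Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. \textbf{616} (2008), 15--46.

\bibitem{Fri} H.~Friedrich, \emph{On the existence of $n$-geodesically complete or future complete solutions of Einstein's field equations with smooth asymptotic structure}, Comm. Math. Phys. \textbf{107} (1986), 587--609.

\bibitem{GL} G.~J.~Galloway and E.~Ling, \emph{A CMC existence result for expanding cosmological spacetimes}, arXiv preprint, 2024.

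\bibitem{Ger83} C.~Gerhardt, \emph{$H$-surfaces in Lorentzian manifolds}, Comm. Math. Phys. \textbf{89} (1983), 523--553.

\bibitem{Ger00} C.~Gerhardt, \emph{Hypersurfaces of prescribed mean curvature in Lorentzian manifolds}, Math. Z. \textbf{235} (2000), 83--97.

\bibitem{GH} G.~W.~Gibbons and S.~W.~Hawking, \emph{Cosmological event horizons, thermodynamics, and particle creation}, Phys. Rev. D \textbf{15} (1977), 2738--2751.

\bibitem{GGM} N.~Gigli, M.~Graf, R.~J.~McCann, A.~Ohanyan, E.~Woolgar, and M.~Zanardini, \emph{Almost-splitting of spacetimes under timelike sectional curvature bounds}, arXiv:2610.10051.

\bibitem{GKOS} M.~Graf, E.-A.~Kontou, A.~Ohanyan, and B.~Schinnerl, \emph{Hawking-type singularity theorems for worldvolume energy inequalities}, arXiv preprint, 2022.

\bibitem{GrL} M.~Gromov and H.~B.~Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES \textbf{58} (1983), 83--196.

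\bibitem{HM} S.~W.~Hawking and I.~G.~Moss, \emph{Supercooled phase transitions in the very early universe}, Phys. Lett. B \textbf{110} (1982), 35--38.

\bibitem{Ilm} T.~Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. \textbf{108} (1994), no.~520.

\bibitem{KS} M.~Kleban and L.~Senatore, \emph{Inhomogeneous anisotropic cosmology}, J. Cosmol. Astropart. Phys. (2016), no.~10, 022.

\bibitem{McC} R.~J.~McCann, \emph{Displacement convexity of Boltzmann's entropy characterizes the strong energy condition from general relativity}, Camb. J. Math. \textbf{8} (2020), 609--681.

\bibitem{MM} V.~Moncrief and P.~Mondal, \emph{Could the universe have an exotic topology?}, Pure Appl. Math. Q. \textbf{15} (2019), 921--966.

\bibitem{Oha} A.~Ohanyan, \emph{Cosmological rigidity via $p$-harmonic temporal functions}, arXiv:2611.01456.

\bibitem{Rin} H.~Ringstr\"om, \emph{Future stability of the Einstein-non-linear scalar field system}, Invent. Math. \textbf{173} (2008), 123--208.

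\bibitem{TG} J.-H.~Treude and J.~D.~E.~Grant, \emph{Volume comparison for hypersurfaces in Lorentzian manifolds and singularity theorems}, Ann. Global Anal. Geom. \textbf{43} (2013), 233--251.

\bibitem{Wald} R.~M.~Wald, \emph{Asymptotic behavior of homogeneous cosmological models in the presence of a positive cosmological constant}, Phys. Rev. D \textbf{28} (1983), 2118--2120.

\end{thebibliography}

\end{document}
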